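\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ve}{\varepsilon}
\newcommand{\inn}[1]{\langle #1\rangle}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\spn}{span}

\title{Isolation of Atomic Measures for\\ Multiplicative Semigroups of Large Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Sigma\subset\NN$ be the multiplicative semigroup generated by seven or more pairwise coprime integers. We prove that
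\[
\lim_{\delta\to0}\ \sup_\mu\ \mu\{x\in\RR/\ZZ:\ 0<\inn{x}<\delta\}=0,
\]
where $\mu$ runs over all $\Sigma$-invariant probability measures and $\inn{\cdot}$ is the distance to the nearest integer. Hence limits of long periodic orbits have no atoms. Moreover, with eight generators $\Sigma$ is a Kazhdan set and is not a rigidity sequence. This answers, for such semigroups, questions of Bergelson, del Junco, Lema\'nczyk and Rosenblatt and of Badea and Grivaux. They were posed for two generators, and that case remains open. For two generators we show that $3^n$ has $N^{1-o(1)}$ non-zero binary digits on average over $n\le N$.
\end{abstract}

\section{Introduction}

Actions of higher-rank abelian groups tend to have very few invariant objects. The model case is the action on $\TT=\RR/\ZZ$ of a multiplicative semigroup
\begin{equation}\label{eq:Sigma}
\Sigma=\{q_1^{n_1}\cdots q_d^{n_d}:\ n_1,\dots,n_d\ge0\},
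\end{equation}
where $q_1,\dots,q_d\ge2$ are pairwise coprime. Furstenberg \cite{Fur} proved that for $d\ge2$ every proper closed invariant set is finite, and Berend \cite{Ber} extended this to tori and solenoids. Furstenberg's conjecture that Lebesgue measure is the only non-atomic invariant probability measure is open. It was proved for ergodic measures of positive entropy by Rudolph \cite{Rud} and Johnson \cite{Joh}. Einsiedler and Fish \cite{EFi} removed the entropy assumption for semigroups of polynomial growth, which are never finitely generated.

The topological theory rests on an isolation principle: a closed invariant set that accumulates at the fixed point $0$ is the whole circle. It is natural to ask for the same principle for measures. Can invariant measures with no atom at $0$ converge to the Dirac mass at $0$? For $d=1$ they can. For $d\ge2$, long periodic orbits are expected to equidistribute, and Bourgain, Lindenstrauss, Michel and Venkatesh \cite{BLMV} showed that they become dense at an explicit rate. This does not prevent almost all of their mass from gathering at $0$.

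Two related questions come from harmonic analysis. An infinite set $\Sigma\subset\NN$ is a \emph{rigidity sequence} if some non-atomic probability measure $\mu$ on $\TT$ satisfies
\begin{equation}\label{eq:rigid}
\widehat\mu(s)\to1\qquad\text{as } s\to\infty,\ s\in\Sigma .
\end{equation}
It is a \emph{Kazhdan set} if, for some $\eta>0$, every unitary operator $U$ admitting a unit vector $v$ with $\sup_{s\in\Sigma}\|U^sv-v\|<\eta$ has a non-zero fixed vector. Bergelson, del Junco, Lema\'nczyk and Rosenblatt \cite{BJLR} asked whether $\{2^m3^n\}$ is a rigidity sequence, and Badea and Grivaux \cite{BG} asked whether it is a Kazhdan set. Disproving a conjecture of Lyons, Badea and Grivaux showed that for every finitely generated $\Sigma$ some non-atomic measure has $\inf_{s\in\Sigma}|\widehat\mu(s)|>0$. To our knowledge, all three questions were open for every semigroup \eqref{eq:Sigma} with $d\ge2$. Our main result answers them when the rank is large.

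\begin{theorem}\label{thm:main}
Let $\Sigma$ be as in \eqref{eq:Sigma}.
\begin{enumerate}
\item[(a)] If $d\ge7$, then for every $\ve>0$ there is $\delta>0$ such that every $\Sigma$-invariant probability measure $\mu$ on $\TT$ satisfies $\mu\{0<\inn{x}<\delta\}\le\ve$.
\item[(b)] If $d\ge8$, there is $\eta>0$ such that every probability measure $\mu$ on $\TT$ with $\operatorname{Re}\widehat\mu(s)>1-\eta$ for all $s\in\Sigma$ has an atom at $0$. Consequently $\Sigma$ is a Kazhdan set and is not a rigidity sequence.
\end{enumerate}
\end{theorem}

No assumption on entropy is made. The constants $\delta$ and $\eta$ are ineffective, and our proof does not reach the original case $d=2$.

\begin{corollary}\label{cor:main}
Let $d\ge7$.
\begin{enumerate}
\item[(a)] If the largest atom of the $\Sigma$-invariant probability measure $\mu_j$ tends to $0$ as $j\to\infty$, then every weak$^*$ limit of $(\mu_j)$ is non-atomic.
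\item[(b)] There is $c>0$ such that $|\widehat\mu(k)|\le1-c$ for all non-atomic $\Sigma$-invariant probability measures $\mu$ and all $k\neq0$. Also
\[
\Big|\sum_{g\in H}e^{2\pi i ag/N}\Big|\le(1-c)|H|
\]
whenever $\gcd(a,N)=1$ and $H$ is a non-trivial subgroup of $(\ZZ/N\ZZ)^\times$ containing $q_1,\dots,q_d$.
\end{enumerate}
\end{corollary}

By (a), the non-atomic invariant measures form a compact set, and Furstenberg's conjecture for $\Sigma$ would imply equidistribution of long periodic orbits. Part (b) needs no lower bound on $|H|$ in terms of $N$. By comparison, the sum-product estimate of \cite{BGK} requires $|H|>N^\ve$, and the bounds in \cite{KS} for subgroups of polylogarithmic size give a gap that decays with $N$.

The method also applies to digits. Let $w_b(s)$ be the number of non-zero digits of $s$ in base $b$. For the integers $s$ considered below one expects $w_b(s)\asymp\log s$. The lower bounds known for individual $s$ are of order $\log\log s/\log\log\log s$ \cite{Ste,BK}.

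\begin{theorem}\label{thm:digits}
Let $b=q_1$, and let $\Sigma'$ be generated by $q_2,\dots,q_d$. Choose $s$ uniformly at random from $\Sigma'\cap[1,e^R]$.
\begin{enumerate}
\item[(a)] If $d\ge7$, then for every $\ve>0$ there is $c>0$ such that, for all large $R$, we have $w_b(s)\ge cR$ with probability at least $1-\ve$.
\item[(b)] If $d\ge2$, the mean of $w_b(s)$ is $R^{1-o(1)}$. In particular $\sum_{n\le N}w_2(3^n)=N^{2-o(1)}$.
\end{enumerate}
\end{theorem}

A related isolation argument appears in the work of Aka, Gorodnik, Vishe and Yifrach \cite{AGVY}, which builds on \cite{Ber,Sha}. They raise the rank of a group of units by adjoining a $p$-adic place. They then study orbits passing near a periodic point, and they measure vectors by an invariant product of real and $p$-adic absolute values. We measure each visit of an orbit to the fixed point by a product of this kind. The visit then occupies a simplex in $\NN^d$, whose size is read off from the product. The classical step of expanding a small displacement controls only a thin layer around this simplex, so we count simplices instead. A cube $L$ times larger than the simplices has room for $L^d$ of them, but we show that it contains only $O(L)$, except at $O(L^5\log L)$ dyadic scales. Each added place gains a factor $L$, and seven of them outweigh the exceptions.

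The count is a statement of Subspace Theorem type. It contains the bound of Bugeaud, Corvaja and Zannier \cite{BCZ} for $\gcd(2^n-1,3^n-1)$, and counting exceptional scales is an idea familiar from, for example, \cite{BE}. The quantitative theorem of Evertse and Ferretti \cite{EF} loses a factor exponential in the dimension, which we cannot afford. We therefore give a direct proof along the lines of \cite{Sch,FW,EF}, in which exterior powers are replaced by a passage to initial forms. The only deep result that we quote is Evertse's version of Roth's lemma \cite{Ev}.

\subsection{Organisation of the paper}
Section \ref{sec:not} fixes notation. Section \ref{sec:cells} translates visits to the fixed point into rational approximations and states the counting theorem, which is proved in Sections \ref{sec:lattice} and \ref{sec:roth}. The two parts of the main theorem are proved in Sections \ref{sec:inv} and \ref{sec:kaz}. Section \ref{sec:digits} treats digits.

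\section{Notation}\label{sec:not}

Let $S$ be the set of primes dividing $q_1\cdots q_d$, and let $|\cdot|_p$ be the $p$-adic absolute value. Implied constants depend only on $q_1,\dots,q_d$ unless stated otherwise. For $R\ge0$ put $\Sigma(R)=\Sigma\cap[1,e^R]$. Counting lattice points in a simplex gives
\begin{equation}\label{eq:count}
|\Sigma(R)|=c_\Sigma R^d+O(1+R^{d-1}),\qquad c_\Sigma>0 .
\end{equation}
Let $\QQ_\Sigma=\{a/s:a\in\ZZ,\ s\in\Sigma\}$. Since the $q_i$ are pairwise coprime, each $r\in\QQ_\Sigma$ has a denominator $\den(r)\in\Sigma$ such that
\[
\{s\in\Sigma: sr\in\ZZ\}=\den(r)\Sigma .
\]
The height of a reduced fraction is $H(a/a')=\max(|a|,|a'|)$. For a polynomial $P$ we write $\|P\|_1$ for the sum of the absolute values of its coefficients. A \emph{dyadic interval} is an interval $[2^k,2^{k+1})$ with $k\ge0$.

\section{Cells and rational approximations}\label{sec:cells}

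For $x\in\RR$ and $r\in\QQ_\Sigma$ define the \emph{depth} and the \emph{truncated depth} by
\[
h(x,r)=-\log\big(\den(r)|x-r|\big),\qquad h_R(x,r)=\min\{h(x,r),\,R-\log\den(r)\}.
\]
We allow $h(x,r)=\infty$. If the $q_i$ are primes dividing $\den(r)$, then $e^{-h(x,r)}=|x-r|\prod_{p\in S}|r|_p$. This is the product of the real and $p$-adic absolute values of the vector $(x,0)-r$, and it is unchanged when the vector is multiplied by an $S$-unit.

For $0<\delta<1/2$, the \emph{cell} of $r$ is
\[
C(r)=\{s\in\den(r)\Sigma:\ s|x-r|<\delta\}.
\]
The following facts are immediate from the definitions.

\begin{lemma}\label{lem:cells}
The set $\{s\in\Sigma:\inn{sx}<\delta\}$ is the disjoint union of the cells. If $C(r)$ meets $\Sigma(R)$, then $\den(r)\in\Sigma(R)$, $h(x,r)>\log(1/\delta)$ and
\[
C(r)\cap\Sigma(R)\subset\den(r)\,\Sigma\big(h_R(x,r)\big).
\]
\end{lemma}

We need to know that many deep cells cannot lie close together.

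\begin{definition}
Let $K\ge2$ and $0<\kappa\le1$. A \emph{$(K,\kappa)$-configuration of size $R\ge1$} consists of $x\in\RR$, positive integers $s_1,\dots,s_K$ with all prime factors in $S$, integers $a_1,\dots,a_K$ and reals $\rho_1,\dots,\rho_K\ge0$. We require the fractions $r_j=a_j/s_j$ to be distinct, and
\[
|s_jx-a_j|\le e^{-\rho_j},\qquad s_je^{\rho_j}\le e^R,\qquad \rho_1+\dots+\rho_K\ge(1+\kappa)R .
\]
\end{definition}

\begin{theorem}\label{thm:scales}
The set of sizes of $(K,\kappa)$-configurations meets only
\[
O\big(K^5\kappa^{-2}\log(K/\kappa)\big)
\]
dyadic intervals.
\end{theorem}

Note that $x$ may vary with the configuration. In particular the sizes are bounded, and we obtain

\begin{corollary}\label{cor:sharp}
Given $K$ and $\kappa$, the following holds for all large $R$, uniformly in $x$. If $\mathcal R\subset\QQ_\Sigma$ has at most $K$ elements and $h_R(x,r)\ge0$ for all $r\in\mathcal R$, then
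\[
\sum_{r\in\mathcal R}h_R(x,r)<(1+\kappa)R .
\]
\end{corollary}

\begin{proof}
Otherwise $|\mathcal R|\ge2$, and the choice $s_j=\den(r_j)$, $\rho_j=h_R(x,r_j)$ gives an $(|\mathcal R|,\kappa)$-configuration of size $R$.
\end{proof}

\section{The lattice of relations}\label{sec:lattice}

Throughout this section we fix a $(K,\kappa)$-configuration whose size satisfies
\begin{equation}\label{eq:Rlarge}
\kappa R\ge4K\log K .
\end{equation}
We divide the $s_j$ by their greatest common divisor and multiply $x$ by it, so that $\gcd(s_1,\dots,s_K)=1$. Put $n=K-1$ and
\[
V=\{y\in\QQ^K: y_1+\dots+y_K=0\},\qquad \Lambda=\{y\in V: y_j\in s_j\ZZ\text{ for all }j\}.
\]
Set $A_{j,\infty}=s_je^{\rho_j}$ and $A_{j,p}=|s_j|_p$ for $p\in S$. Then $|\log A_{j,v}|\le R$ for all $v\in S\cup\{\infty\}$. We use the norm $\|y\|=\max_j|y_j|/A_{j,\infty}$. Thus
\begin{equation}\label{eq:local}
|y_j|\le\|y\|A_{j,\infty},\qquad |y_j|_p\le A_{j,p}\qquad(y\in\Lambda,\ p\in S).
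\end{equation}
For each $v$, let $J_v$ be obtained from $\{1,\dots,K\}$ by removing an index at which $A_{j,v}$ is largest. The $y_j$ with $j\in J_v$ are integral coordinates on $V\cap\ZZ^K$. For $v=p$ the removed value is $1$, so the product formula gives
\begin{equation}\label{eq:E}
E:=\sum_v\sum_{j\in J_v}\log A_{j,v}=\sum_j\rho_j-\log\max_jA_{j,\infty}\ge\kappa R .
\end{equation}
Let $e^{\theta_1}\le\dots\le e^{\theta_n}$ be the successive minima of $\Lambda$, realised by linearly independent vectors $u_1,\dots,u_n$. Put $\Delta=\kappa R/(2K^2)$.

\begin{lemma}\label{lem:gap}
We have $|\theta_l|\le R$ for all $l$, and
\begin{equation}\label{eq:mink}
\theta_1+\dots+\theta_n\le-E+n\log n .
\end{equation}
There is $k$ with $1\le k<n$ such that $\theta_{k+1}-\theta_k\ge\Delta$ and $T:=\spn(u_1,\dots,u_k)$ is orthogonal to $\mathbf r=(r_1,\dots,r_K)$.
\end{lemma}

\begin{proof}
Non-zero vectors of $\Lambda$ have norm at least $e^{-R}$. The vectors $s_is_j(\mathbf e_i-\mathbf e_j)\in\Lambda$ span $V$ and have norm at most $e^R$. Hence $|\theta_l|\le R$. In the coordinates indexed by $J_\infty$, the lattice $\Lambda$ has covolume at most $\prod_js_j$, and the unit ball contains the box $|y_j|\le A_{j,\infty}/n$. Minkowski's second theorem now gives \eqref{eq:mink}.

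Let $y\in\Lambda$ and $\|y\|<1/K$. The integer $\sum_jy_jr_j=\sum_jy_j(r_j-x)$ has absolute value at most $K\|y\|<1$, so it is zero. Since $\mathbf r$ is not constant, it is not orthogonal to $V$. Therefore $\theta_n\ge-\log K$. On the other hand, \eqref{eq:Rlarge}, \eqref{eq:E} and \eqref{eq:mink} give
\[
\theta_1\le-\kappa R/K+\log K<-\log K .
\]
Let $k'$ be the largest index with $\theta_{k'}<-\log K$. Then $k'<n$ and $\theta_{k'+1}-\theta_1\ge\kappa R/(2K)$, so some $k\le k'$ has the required properties.
\end{proof}

Next we show that $T$ has large height. The use of coordinatewise products is adapted from the description of the exceptional subspace in \cite{EF}.

\begin{lemma}\label{lem:height}
The coordinates $y_1,\dots,y_n$ on $V$ can be reordered as $z_1,\dots,z_n$ so that $z_1,\dots,z_k$ are linearly independent on $T$, and so that the relation
\[
z_{k+1}=\xi z_k+\xi_{k-1}z_{k-1}+\dots+\xi_1z_1
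\]
valid on $T$ satisfies $\log H(\xi)\ge\Delta/K$.
\end{lemma}

\begin{proof}
Choose $k$ of the coordinates $y_1,\dots,y_n$ that are independent on $T$, and express each of the other $n-k$ through them on $T$. Let $H$ be the largest height of a coefficient in these equations. It suffices to show that $H^k\ge e^\Delta$. Suppose not.

After clearing denominators, the equations and the vector $(1,\dots,1)$ give a spanning set of $T^\perp\subset\QQ^K$ consisting of integer vectors $c$ with $\max_j|c_j|\le H^k$. For such a $c$ and $l\le k$, consider the coordinatewise product $c*u_l$. Its coordinates sum to zero, so it lies in $\Lambda$. Its norm is at most $H^ke^{\theta_k}<e^{\theta_{k+1}}$, so it lies in $T$. By linearity $c*T\subset T$ for every $c\in T^\perp$, and in particular for $c=\mathbf r$.

It follows that each $y\in T$ satisfies $\sum_jy_jr_j^i=0$ for all $i\ge0$. As the $r_j$ are distinct, $y=0$. This contradicts $k\ge1$.
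\end{proof}

Let $t_1,\dots,t_n$ be the basis of $V^*$ dual to $u_1,\dots,u_n$.

\begin{lemma}\label{lem:basis}
There are linear forms $f_l\in z_l+\spn(z_1,\dots,z_{l-1})$ for $1\le l\le n$, and a permutation $(\varphi_l)$ of $(\theta_l)$, with the following properties.
\begin{enumerate}
\item[(a)] Each $t_l$ is a linear combination of those $f_{l'}$ for which $\varphi_{l'}\ge\theta_l$.
\item[(b)] $f_{k+1}\in z_{k+1}-\xi z_k+\spn(z_1,\dots,z_{k-1})$.
\item[(c)] The number $G:=\varphi_{k+1}-\varphi_k$ satisfies $\Delta\le G\le2R$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $f\in V^*$ put $\nu(f)=\min\{\theta_l:f(u_l)\ne0\}$, with $\nu(0)=\infty$. Choose $f_l$ in the stated affine space with $\varphi_l=\nu(f_l)$ as large as possible. If $g\in\spn(z_1,\dots,z_{l-1})$, then $\nu(f_l+g)\le\varphi_l$, and the ultrametric inequality forces $\nu(f_l+g)=\min(\varphi_l,\nu(g))$. By induction,
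\[
\nu\Big(\sum_lc_lf_l\Big)=\min\{\varphi_l:c_l\ne0\}.
\]
So each space $\{\nu\ge a\}$ is spanned by the $f_l$ with $\varphi_l\ge a$, and also by the $t_l$ with $\theta_l\ge a$. This proves (a) and shows that $(\varphi_l)$ is a permutation of $(\theta_l)$.

The forms vanishing on $T$ are those with $\nu\ge\theta_{k+1}$, and they are spanned by $n-k$ of the $f_l$. None of $f_1,\dots,f_k$ vanishes on $T$. Hence $f_{k+1}$ does, which gives (b), and $\varphi_k\le\theta_k<\theta_{k+1}\le\varphi_{k+1}$, which gives (c).
\end{proof}

Finally we define modified weights by $\psi_{k+1}=\varphi_k$ and $\psi_l=\varphi_l$ for $l\ne k+1$. Then
\begin{equation}\label{eq:psi}
|\psi_l|\le R,\qquad\psi_k=\psi_{k+1},\qquad\sum_l\psi_l=\sum_l\theta_l-G .
\end{equation}

\section{Counting exceptional scales}\label{sec:roth}

In this section we prove Theorem \ref{thm:scales}. We use the following special case of \cite[Theorem~3]{Ev}.

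\begin{theorem}[Roth's lemma]\label{thm:roth}
Let $m\ge2$, and let $D_1,\dots,D_m$ be positive integers with $D_i/D_{i+1}\ge2m^3$. Let $Q\in\ZZ[X_1,\dots,X_m]$ be non-zero, of degree at most $D_i$ in $X_i$. Suppose that $\xi_1,\dots,\xi_m\in\QQ$ satisfy
\[
D_i\log H(\xi_i)>(3m^3)^m\big(D_1+\dots+D_m+\log\|Q\|_1\big)\qquad(1\le i\le m).
\]
Then the Taylor expansion of $Q$ at $(\xi_1,\dots,\xi_m)$ contains a term $\prod_i(X_i-\xi_i)^{o_i}$ with $\sum_io_i/D_i<1$.
\end{theorem}

Put
\[
\ve=\frac{\kappa}{4(|S|+3)K^3},\qquad m=\Big\lceil\frac{16(|S|+2)}{K\ve^2}\Big\rceil\asymp K^5\kappa^{-2}.
\]
We will show that there are no $m$ configurations with sizes $R_1,\dots,R_m$ satisfying
\begin{equation}\label{eq:chain}
R_1\ge(3m^3)^{m+1},\qquad R_{i+1}\ge4m^3R_i .
\end{equation}
The sizes then meet only $O(m\log m)$ dyadic intervals, as claimed.

Suppose that such configurations exist. Each satisfies \eqref{eq:Rlarge}. We add a subscript $i$ to the objects that Section \ref{sec:lattice} attaches to the $i$th one; in particular $\xi_i$ is now its number $\xi$. Set $Y=KR_m$, $D_i=\lceil Y/R_i\rceil$ and $|D|=\sum_iD_i$. Then
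\begin{equation}\label{eq:degrees}
D_i\ge K,\qquad Y\le D_iR_i\le2Y,\qquad D_i/D_{i+1}\ge2m^3,\qquad|D|\le2mY/R_1 .
\end{equation}
We work with polynomials on $V^m$ that are homogeneous of degree $D_i$ on the $i$th factor. They form a space of dimension $\mathcal N\le K^{|D|}$. For an exponent array $\alpha=(\alpha_{il})$ and a weight array $w=(w_{il})$, each with $n$ entries in the $i$th block, write
\[
\alpha\cdot w=\sum_{i,l}\alpha_{il}w_{il},\qquad M(w)=\sum_i\frac{D_i}{n}\sum_lw_{il}.
\]

\begin{lemma}\label{lem:aux}
There is a non-zero polynomial $P$ as above, with integer coefficients and $\|P\|_1\le K^{3|D|}$ in the coordinates $z_{il}$, with the following properties.
\begin{enumerate}
\item[(a)] For each $v\in S\cup\{\infty\}$, every monomial $y^\alpha$ of $P$ in the coordinates $y_{ij}$, $j\in J_{i,v}$, satisfies $\alpha\cdot w_v\le M(w_v)+\ve mY$, where $w_v=(\log A_{i,j,v})$.
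\item[(b)] Every monomial $z^\alpha$ of $P$ satisfies $\alpha\cdot\psi\le M(\psi)+\ve mY$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose an exponent array $\alpha$ uniformly at random. Its blocks are independent. In a block of degree $D$ we have, for $l\ne l'$,
\[
\mathbb E\,\alpha_l=\frac Dn,\qquad\mathbb E\,\alpha_l\alpha_{l'}=\frac{D(D-1)}{n(n+1)},\qquad\mathbb E\,\alpha_l(\alpha_l-1)=\frac{2D(D-1)}{n(n+1)} .
\]
So the variance of $\sum_l\alpha_lw_l$ is $D(D+n)/(n+1)$ times the variance of the list $w_1,\dots,w_n$. If $|w_{il}|\le R_i$ for all $i,l$, then by \eqref{eq:degrees} the variable $\alpha\cdot w$ has mean $M(w)$ and variance at most $8mY^2/K$. By Chebyshev's inequality, each of the $|S|+2$ conditions in the lemma forbids at most $8\mathcal N/(K\ve^2m)$ monomials.

In total we impose at most $\mathcal N/2$ linear equations on the coefficients of $P$. A change of coordinates replaces at most one variable in each block by minus the sum of the new variables. So the equations have integer coefficients of size at most $K^{|D|}$. Siegel's lemma gives a non-zero integer solution with entries at most $\mathcal NK^{|D|}$.
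\end{proof}

\begin{lemma}\label{lem:weight}
Every monomial $f^\beta$ of $P$ in the coordinates $f_{il}$ satisfies
\[
\beta\cdot\varphi\ge M(\theta)-(|S|+2)\ve mY .
\]
\end{lemma}

\begin{proof}
Substitute $\sum_lt_{il}u_{il}$ for the $i$th vector variable and write $P=\sum_\beta p_\beta t^\beta$. The $p_\beta$ are integers. For each $v$ we estimate them using the coordinates indexed by the sets $J_{i,v}$. In these coordinates $P$ has integer coefficients and $\|P\|_1\le K^{4|D|}$. By \eqref{eq:local} and Lemma \ref{lem:aux}(a),
\begin{align*}
\log|p_\beta|_p&\le M(w_p)+\ve mY\qquad(p\in S),\\
\log|p_\beta|&\le M(w_\infty)+\ve mY+\beta\cdot\theta+5|D|\log K .
\end{align*}
If $p_\beta\ne0$, the left-hand sides have a non-negative sum. By \eqref{eq:E} and \eqref{eq:mink},
\[
\sum_vM(w_v)=\sum_i\frac{D_i}{n}E_i\le-M(\theta)+|D|\log K .
\]
Hence
\[
\beta\cdot\theta\ge M(\theta)-(|S|+1)\ve mY-6|D|\log K\ge M(\theta)-(|S|+2)\ve mY,
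\]
where the last step uses \eqref{eq:chain} and \eqref{eq:degrees}. By Lemma \ref{lem:basis}(a), $t^\beta$ is a combination of monomials $f^{\beta'}$ with $\beta'\cdot\varphi\ge\beta\cdot\theta$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:scales}]
We reduce $P$ to one variable per block. To a block of exponents, with $k=k_i$, attach the vector
\[
(\alpha_n,\dots,\alpha_{k+2},\ \alpha_{k+1}+\alpha_k,\ \alpha_{k-1},\dots,\alpha_1).
\]
Let $\gamma(\alpha)$ be the concatenation of these vectors over the $m$ blocks. We grade polynomials in the $z_{il}$ by $\gamma$ and order the grades lexicographically. The top graded component of a product is the product of the top components.

By Lemma \ref{lem:basis}, the top component $\tilde f_{il}$ of $f_{il}$ equals $z_{il}$, except that
\[
\tilde f_{i,k_i+1}=z_{i,k_i+1}-\xi_iz_{i,k_i}.
\]
The products $\tilde f^\beta$ are linearly independent, and $\tilde f^\beta$ has grade $\gamma(\beta)$. Write $P=\sum_\beta c_\beta f^\beta$, and let $\gamma_0$ be the largest $\gamma(\beta)$ with $c_\beta\ne0$. Then the top component of $P$ is $\sum_{\gamma(\beta)=\gamma_0}c_\beta\tilde f^\beta$. In it we set $z_{i,k_i+1}=X_i$ and all other variables equal to $1$. We obtain
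\[
Q=\sum_{\gamma(\beta)=\gamma_0}c_\beta\prod_i(X_i-\xi_i)^{o_i},\qquad o_i=\beta_{i,k_i+1}.
\]
A monomial of grade $\gamma_0$ is determined by $(o_i)$. So $Q\neq0$, and its coefficients in the $X_i$ are among those of $P$ in the $z_{il}$. In particular they are integers and $\|Q\|_1\le K^{3|D|}$.

Consider a term of $Q$ with $c_\beta\ne0$. By \eqref{eq:psi}, the number $\beta\cdot\psi$ depends only on $\gamma(\beta)$. Since $P$ has a monomial $z^\alpha$ of grade $\gamma_0$, Lemma \ref{lem:aux}(b) gives
\[
\beta\cdot\varphi=\beta\cdot\psi+\sum_io_iG_i\le M(\theta)-\sum_i\frac{D_i}{n}G_i+\ve mY+\sum_io_iG_i .
\]
We have $D_iG_i/n\ge\kappa Y/(2K^3)$. Comparing with Lemma \ref{lem:weight}, we find
\[
\sum_io_iG_i\ge\frac{m\kappa Y}{2K^3}-(|S|+3)\ve mY=\frac{m\kappa Y}{4K^3}.
\]
As $G_i\le2R_i\le4Y/D_i$, every term of $Q$ satisfies
\begin{equation}\label{eq:index}
\sum_i\frac{o_i}{D_i}\ge\frac{m\kappa}{16K^3}\ge1 .
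\end{equation}
On the other hand, Lemma \ref{lem:height}, \eqref{eq:chain} and \eqref{eq:degrees} give
\[
D_i\log H(\xi_i)\ge\frac{\kappa Y}{2K^3}>(3m^3)^m\,\frac{2mY}{R_1}(1+3\log K)\ge(3m^3)^m\big(|D|+\log\|Q\|_1\big).
\]
Thus \eqref{eq:index} contradicts Theorem \ref{thm:roth}.
\end{proof}

\section{Proof of the main theorem: invariant measures}\label{sec:inv}

Given $\tau>0$ and $R$, a cell $C(r)$ meeting $\Sigma(R)$ is called \emph{short} if $h(x,r)<\tau R$, and \emph{long} otherwise. Our main tool is the following proposition.

\begin{proposition}\label{prop:short}
Let $d\ge7$ and $\ve>0$. For all sufficiently small $\delta,\tau>0$, all sufficiently large $R$ and all $x\in\RR$, the following hold.
\begin{enumerate}
\item[(a)] The short cells contain at most $\ve|\Sigma(R)|$ elements of $\Sigma(R)$.
\item[(b)] There are fewer than $\lceil4/\tau\rceil$ long cells.
\end{enumerate}
\end{proposition}

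\begin{proof}
A long cell has $h_{2R}(x,r)\ge\tau R$. So (b) follows from Corollary \ref{cor:sharp}, applied at size $2R$ with $\kappa=1$.

For (a), fix an integer $B\ge1+\log(q_1\cdots q_d)$. Let $L\ge1$ be a power of two. Call the pair $(k,L)$ \emph{bad} if there is a $(2BL,1)$-configuration of size $BL2^k$, and \emph{good} otherwise. By Theorem \ref{thm:scales}, for each $L$ there are $O(L^5\log2L)$ bad pairs.

Suppose that $(k,L)$ is good, and that $\rho=2^k$ satisfies $L\rho\le R$. Identify elements of $\Sigma$ with their exponent vectors, and cover $\Sigma(R)$ by $O((R/L\rho)^d)$ cubes of side $L\rho$. We claim that each cube contains $\den(r)$ for fewer than $2BL$ numbers $r$ with $h(x,r)\ge\rho$. Otherwise, let $r_1,\dots,r_{2BL}$ be such numbers and let $s_0\in\Sigma$ be the lowest corner of the cube. Then the real number $s_0x$, together with
\[
s_j=\den(r_j)/s_0,\qquad a_j=\den(r_j)r_j,\qquad\rho_j=\rho,
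\]
is a $(2BL,1)$-configuration of size $BL\rho$. This proves the claim.

A cell of depth less than $2\rho$ has $O(\rho^d)$ elements. So the cells with depth in $[\rho,2\rho)$ contain
\begin{equation}\label{eq:onescale}
O\big(L\cdot(R/L\rho)^d\cdot\rho^d\big)=O(L^{1-d}R^d)
\end{equation}
elements of $\Sigma(R)$.

For large $k$ the pair $(k,1)$ is good. For such $k$, let $L_k\le2^k$ be the largest power of two such that $(k,L)$ is good for all powers of two $L\le L_k$. If $L_k=L$, then $2^k=L$ or $(k,2L)$ is bad. Since $d\ge7$,
\begin{equation}\label{eq:sum}
\sum_kL_k^{1-d}\ll\sum_{L=1,2,4,\dots}L^{6-d}\log2L<\infty .
\end{equation}
Apply \eqref{eq:onescale} with the largest power of two $L\le\min(L_k,R/2^k)$. Short cells have depth between $\log(1/\delta)$ and $\tau R$. Hence the proportion of $\Sigma(R)$ that they occupy is
\[
\ll\sum_{\frac12\log(1/\delta)\le2^k\le\tau R}\Big(L_k^{1-d}+(2^k/R)^{d-1}\Big)\ll\sum_{2^k\ge\frac12\log(1/\delta)}L_k^{1-d}+\tau^{d-1}.
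\]
By \eqref{eq:sum}, this is at most $\ve$ when $\delta$ and $\tau$ are small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
Take $\delta$ and $\tau$ from Proposition \ref{prop:short}, and let $0<\delta'<\delta$. If $s\in C(r)$ and $\inn{sx}\ge\delta'$, then $\log s$ lies in an interval of length $\log(\delta/\delta')$ that depends only on $x$ and $r$. By \eqref{eq:count}, each long cell contains $O_{\delta'}(R^{d-1})$ such elements of $\Sigma(R)$. Hence, uniformly in $x$,
\[
\frac{\#\{s\in\Sigma(R):\delta'\le\inn{sx}<\delta\}}{|\Sigma(R)|}\le\ve+O_{\delta',\tau}(1/R).
\]
The integral of the left-hand side against an invariant measure $\mu$ equals $\mu\{\delta'\le\inn{x}<\delta\}$. Let $R\to\infty$, and then $\delta'\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Let $\mu$ be invariant, with all atoms of mass at most $\lambda$. The image $\nu$ of $\mu\times\mu$ under $(x,x')\mapsto x-x'$ is invariant, and $\nu(\{0\})\le\lambda$. With $\delta$ as in Theorem \ref{thm:main}(a), every open arc $I$ of length $\delta$ satisfies
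\[
\mu(I)^2\le\nu\{\inn{x}<\delta\}\le\ve+\lambda .
\]
This proves (a). If $\lambda\le1/2$ and we take $\ve=1/4$, then
\[
|\widehat\mu(1)|^2=\int\cos2\pi x\,d\nu\le1-\tfrac14(1-\cos2\pi\delta).
\]
For (b), apply this to the image of a non-atomic invariant measure under $x\mapsto kx$, and to the uniform measure on $aH/N$.
\end{proof}

\section{Proof of the main theorem: the Kazhdan property}\label{sec:kaz}

The measure $\mu$ is no longer assumed invariant, so long cells cannot be averaged away. We show instead that a single long cell dominates every facet of $\Sigma(R)$.

Let $d\ge8$, and let $\Sigma_i$ be the semigroup generated by all $q_j$ with $j\ne i$. Choose $\delta$ and $\tau$ so that Proposition \ref{prop:short} holds with $\ve=1/10$ for each $\Sigma_i$.

\begin{lemma}\label{lem:facets}
Let $R$ be sufficiently large. Suppose that, for every $i$, we have $\inn{sx}<\delta$ for at least $9/10$ of the elements $s\in\Sigma_i(R)$. Then $\inn{x}\le e^{-0.7R}$.
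\end{lemma}

\begin{proof}
Fix $i$. The long cells for $\Sigma_i$ are bounded in number, and they cover at least $8/10$ of $\Sigma_i(R)$. Write $\lambda_r=h_R(x,r)/R\in[0,1]$ for these cells. Lemma \ref{lem:cells} and \eqref{eq:count} give $\sum_r\lambda_r^{d-1}\ge0.8-O_\tau(1/R)$, while Corollary \ref{cor:sharp} gives $\sum_r\lambda_r<1.1$. Hence some $r_i\in\QQ_{\Sigma_i}$ has $h_R(x,r_i)\ge0.7R$.

The denominator of $r_i$ is the same in $\Sigma$ as in $\Sigma_i$. By Corollary \ref{cor:sharp} for $\Sigma$, no two distinct numbers have truncated depth at least $0.7R$. So all the $r_i$ equal one number $r\in\bigcap_i\QQ_{\Sigma_i}=\ZZ$, and $|x-r|\le e^{-0.7R}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
Put $\eta=(1-\cos2\pi\delta)/(20d)$. The hypothesis on $\mu$ gives $\mu\{\inn{sx}\ge\delta\}\le1/(20d)$ for every $s\in\Sigma$. By Markov's inequality, the assumption of Lemma \ref{lem:facets} holds on a set of measure at least $1/2$. So $\mu\{\inn{x}\le e^{-0.7R}\}\ge1/2$ for all large $R$, and $\mu(\{0\})\ge1/2$.

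If $\mu$ is the spectral measure of a unit vector $v$ for a unitary operator $U$, then $\|U^sv-v\|^2=2-2\operatorname{Re}\widehat\mu(s)$, and an atom at $0$ gives a non-zero fixed vector. Thus $\Sigma$ is a Kazhdan set. Finally, suppose that a non-atomic $\mu$ satisfies \eqref{eq:rigid}. Its image under multiplication by a large element of $\Sigma$ is non-atomic and satisfies the hypothesis of (b), which is impossible.
\end{proof}

\section{Digits}\label{sec:digits}

Let $b=q_1$ and $\Sigma'(R)=\Sigma'\cap[1,e^R]$. We study the orbit of $x=b^{-M}$, for which
\begin{equation}\label{eq:trivial}
h(x,0)=M\log b,\qquad\den(x)=b^M,\qquad h(x,x)=\infty .
\end{equation}
If $\inn{s/b^j}\ge b^{-\ell}$, then one of the digits of $s$ in positions $j-1,\dots,j-\ell$ is non-zero. Hence
\begin{equation}\label{eq:digits}
\#\{j\in\ZZ:\inn{s/b^j}\ge b^{-\ell}\}\le\ell\,w_b(s).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:digits}(a)]
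Let $M=\lceil R/\log b\rceil$ and $R_1=M\log b$. Apply Proposition \ref{prop:short} to $\Sigma(2R_1)$ with a small $\ve_1$ in place of $\ve$, and with $\tau\le1/2$. By \eqref{eq:trivial}, $h_{3R_1}(x,0)+h_{3R_1}(x,x)=3R_1$. A long cell $C(r)$ has $h_{3R_1}(x,r)\ge2\tau R_1$. So for large $R$, Corollary \ref{cor:sharp} shows that there is no long cell other than $C(0)$ and $C(x)$.

Consider the pairs $(s,j)$ with $s\in\Sigma'(R)$ and $1\le j\le\log_bs$. The numbers $t=b^{M-j}s\in\Sigma(2R_1)$ are distinct. They are not in $C(0)$, because $tx\ge1$. They are not in $C(x)$, because $b^M\nmid t$. Therefore only $O(\ve_1R|\Sigma'(R)|)$ of the pairs have $\inn{s/b^j}<\delta$.

Choose $\ell$ with $b^{-\ell}\le\delta$. Given $\ve_2>0$, put $c=\ve_2/(4\ell\log b)$. If $\log s\ge\ve_2R$ and $w_b(s)<cR$, then by \eqref{eq:digits} the integer $s$ occurs in at least $\ve_2R/(2\log b)$ of these pairs. So the probability that $w_b(s)<cR$ is $O(\ve_1/\ve_2+\ve_2^{d-1})$ for large $R$. Now choose $\ve_2$ small, and then $\ve_1$.
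\end{proof}

For part (b) we use only Corollary \ref{cor:sharp}, which holds in every rank. Call $y\in\RR$ \emph{$\rho$-free} if $h_\rho(y,r)\le\rho/2$ for all $r\in\QQ_\Sigma$. Taking $r$ to be the nearest integer, we see that a $\rho$-free number has $\inn{y}\ge e^{-\rho/2}$.

\begin{lemma}\label{lem:free}
Let $d\ge2$, and let $L$ be a sufficiently large integer. There is $\rho_*\ge1$, depending on $L$, with the following property. If $\rho\ge\rho_*$ and $y$ is $\rho$-free, then $sy$ is $(\rho/L)$-free for at least a quarter of all $s\in\Sigma(\rho)$.
\end{lemma}

\begin{proof}
Put $\sigma=\rho/L$, $h_r=h_\rho(y,r)$ and $\mathcal R=\{r:h_r>\sigma/2\}$. Corollary \ref{cor:sharp}, with $K=3L$ and $\kappa=1/10$, gives first $|\mathcal R|<3L$ and then $\sum_{r\in\mathcal R}h_r<1.1\rho$.

Suppose that $s\in\Sigma(\rho-\sigma)$ and that $sy$ is not $\sigma$-free. Then there is $r'\in\QQ_\Sigma$ such that $u=\den(r')$ satisfies $\log u<\sigma/2$ and $u|sy-r'|<e^{-\sigma/2}$. Put $r=r'/s$. We have $su=\den(r)w$ with $w\in\Sigma$, and the two inequalities give $h_r>\sigma/2+\log w$. In particular $r\in\mathcal R$.

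Let $u_0=\prod_iq_i^{\lfloor\sigma/\log q_i\rfloor}$. Then $u_0/u\in\Sigma(d\sigma)$, so $su_0/\den(r)\in\Sigma(h_r+d\sigma)$. The number of such $s$ is therefore at most $\sum_{r\in\mathcal R}|\Sigma(h_r+d\sigma)|$. Since $\sigma/2<h_r\le\rho/2$,
\[
\sum_{r\in\mathcal R}(h_r+d\sigma)^d\le\big((\rho/2)^{d-1}+O(\sigma\rho^{d-2})\big)\sum_{r\in\mathcal R}h_r\le\big(0.55+O(1/L)\big)\rho^d .
\]
By \eqref{eq:count}, the proportion of $s\in\Sigma(\rho)$ for which $sy$ is not $\sigma$-free is at most $0.55+O(1/L)+O(L/\rho)$. This is less than $3/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:digits}(b)]
The upper bound is trivial. For the lower bound, fix $L$ as in Lemma \ref{lem:free}. Put $M=\lfloor R/(4\log b)\rfloor$, $\rho_0=2M\log b$ and $\rho_k=\rho_0/L^k$. By \eqref{eq:trivial}, $h_{\rho_0}(x,0)=h_{\rho_0}(x,x)=\rho_0/2$. So for large $R$, Corollary \ref{cor:sharp} shows that $x$ is $\rho_0$-free. For $k\ge1$ let
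\[
W_k=\{t\in\Sigma(\rho_0+\dots+\rho_{k-1}):\ tx\text{ is }\rho_k\text{-free}\}\subset\Sigma(R).
\]
Lemma \ref{lem:free} gives $|W_1|\ge|\Sigma(\rho_0)|/4$. If $\rho_k\ge\rho_*$, it gives at least $|W_k||\Sigma(\rho_k)|/4$ pairs $(t,s)\in W_k\times\Sigma(\rho_k)$ with $ts\in W_{k+1}$. Each product arises from at most $|\Sigma(\rho_k)|$ pairs, so $|W_{k+1}|\ge|W_k|/4$.

For the first $k$ with $\rho_k<\rho_*$ we obtain $|W_k|\gg R^{d-\log4/\log L}$. Each $t\in W_k$ has the form $b^{M-j}s$ with $s\in\Sigma'(R)$, and
\[
\inn{s/b^j}=\inn{tx}\ge e^{-\rho_*}.
\]
By \eqref{eq:digits},
\[
\sum_{s\in\Sigma'(R)}w_b(s)\gg_LR^{d-\log4/\log L}.
\]
Since $|\Sigma'(R)|\asymp R^{d-1}$ and $L$ is arbitrarily large, the theorem follows.
\end{proof}

\end{document}
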